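\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\A{\mathbb A}
\def\CC{\mathbb C}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\O{\mathcal O}
\def\J{\mathcal J}
\def\cH{\mathcal H}
\def\fb{\mathfrak b}
\def\fm{\mathfrak m}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}

\title[Fano hypersurfaces with singularities of arbitrary type]
{Birational rigidity and K-stability of Fano hypersurfaces with singularities of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hypersurface of degree $n+1$ in $\P^{n+1}$, with singular locus of dimension at most $\delta$ and points of multiplicity at most $m$, is birationally superrigid and K-stable if $n \ge 3m(\delta+4)$. Nothing else is assumed about the singularities, and the bound is optimal up to an absolute constant factor. For $n \ge 11$, the same conclusion holds if the singularities are isolated with Milnor numbers at most $(n-8)^{n+1}$. This bound cannot be raised to $(n-2)^{n+1}$.
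\end{abstract}

\maketitle

\section{Introduction}

For $n \ge 3$, smooth hypersurfaces of degree $n+1$ in $\P^{n+1}$ are birationally superrigid \cite{IM71,dF16}; see \cite{Kol19} for the history of this result. This paper is about how singular such a hypersurface can become before it loses the property. Our point of departure is a theorem of de Fernex.

\begin{theorem}[\cite{dF21}]
\label{t:dF}
If $n \ge 5$ and the singularities of a hypersurface $X \subset \P^{n+1}$ of degree $n+1$ are isolated ordinary double points, then $X$ is birationally superrigid and K-stable.
\end{theorem}

Several other classes of singularities have been studied. Under conditions of general position, superrigidity is known for ordinary points of multiplicity at most $n-2$ \cite{Puk02b} and for quadratic singularities \cite{EP14,Puk23}. Cheltsov considered nodal hypersurfaces of dimensions four and five \cite{Che06,Che07}. Without generality conditions, the main theorem of \cite{dF17} applies when the dimension of the singular locus and an invariant defined by Jacobian ideals are at most of the order of $\sqrt n$. Liu and Zhuang \cite{LZ21} treated ordinary points of multiplicity at most $n-5$ for $n \ge 250$. They also allowed multiplicities and singular loci of size $n^{1-\epsilon}$ for $n \gg 0$, provided that the tangent cone at a point of multiplicity $m$ is smooth in codimension $m-1$. Finally, \cite[Remark~3.2]{dF21} covers isolated double points of rank at least 2 for $n \ge 8$.

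Each of these results restricts the analytic type of the singularities. As far as we know, there is no dimension in which they cover all isolated double points. In fact, the word ``ordinary'' cannot simply be deleted from Theorem~\ref{t:dF}: we will exhibit a terminal factorial sextic fivefold with a single double point that is not birationally superrigid.

Our aim is to remove all assumptions on the analytic type.

\begin{theorem}
\label{t:main}
Let $X \subset \P^{n+1}$ be a hypersurface of degree $n+1$ whose singular locus has dimension at most $\delta$, where $\delta \ge 0$. Let $m$ be the largest multiplicity of a point of $X$. Assume that
\[
n \ge 3m(\delta+4)
\]
or, more generally, that $\frac nm - 2\log\frac nm \ge 2\delta+7$. Then $X$ is factorial and terminal, and it is birationally superrigid. In particular, it is not rational.
\end{theorem}

For instance, the theorem applies to all isolated double points when $n \ge 24$, and to double points along loci of dimension up to $n/6-4$. The singularities are not assumed to be log canonical.

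For all $m \ge 2$, the conclusion can fail when $\delta \ge 1$ and $n+1 = m(\delta+2)$, and when $\delta = 0$ and $n+1 = 3m$ (Examples~\ref{e:fibration} and~\ref{e:isolated}). The bound on $n$ is therefore optimal up to a factor of at most 6, and up to a factor tending to 2 as $\delta \to \infty$.

Isolated singularities of larger multiplicity can be handled through their Milnor numbers.

\begin{theorem}
\label{t:Milnor}
Let $n \ge 11$, and let $X \subset \P^{n+1}$ be a hypersurface of degree $n+1$ with isolated singularities. Assume that each singular point has multiplicity at most $n/12$ or Milnor number at most $(n-8)^{n+1}$. Then $X$ is factorial, terminal and birationally superrigid.
\end{theorem}

For comparison, no isolated singularity of $X$ has Milnor number larger than $n^{n+1}$. An ordinary point of multiplicity $n-1$ has Milnor number $(n-2)^{n+1}$, and in general the projection from it induces a nonregular birational involution \cite{Puk02b}. So this bound is also optimal up to an absolute constant factor. We do not determine the best constants in either theorem, and our results do not recover the cases $n \le 10$ of Theorem~\ref{t:dF}.

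The new ingredient is a local inequality (Theorem~\ref{t:local}). It bounds the log canonical threshold of an ideal on an isolated hypersurface singularity in terms of the multiplicity of the ideal, the multiplicity of the point, and the Milnor number. For smooth points, an inequality of this kind was proved in \cite{dFEM04}. The global part of the proof uses Zhuang's idea of doubling the boundary and applying Nadel vanishing \cite{Zhu20}, as do \cite{LZ21} and \cite{dF21}.

Stibitz and Zhuang showed that a birationally superrigid Fano variety is K-stable if its anticanonical $\Q$-divisors are not too singular \cite{SZ19}. Our inequality controls these divisors as well.

\begin{theorem}
\label{t:K}
The hypersurfaces in Theorems~\ref{t:main} and~\ref{t:Milnor} are K-stable, and they carry weak K\"ahler--Einstein metrics.
\end{theorem}

\section{Preliminaries on singularities}

The ground field is $\CC$. The first two subsections collect known results. The last two contain the proof of the local inequality.

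\subsection{Multiplicities}

We write $e_p(Z)$ for the multiplicity of a pure dimensional scheme $Z$ at a closed point $p$. Let $(R,\fm)$ be the local ring of $\A^N$ at the origin $p$. The Samuel multiplicity of an $\fm$-primary ideal $\fb$ is
\[
e(\fb) = \lim_{k \to \infty} \frac{N!\; l(R/\fb^k)}{k^N}.
\]
If $Y = \{F=0\}$ has an isolated singularity at $p$, then the partial derivatives of $F$ form a system of parameters of $R$. The multiplicity of the ideal they generate is the Milnor number $\mu_p(Y)$. We set $\mu_p(Y) = 0$ if $Y$ is smooth at $p$.

Bezout's theorem \cite[Section~12.3]{Ful98}, applied to $N$ general linear combinations of the generators, gives the following bound.

\begin{proposition}
\label{p:Bezout}
If an $\fm$-primary ideal $\fb \subset R$ is generated by polynomials of degree at most $d$, then $e(\fb) \le d^N$. In particular, an isolated singularity of a hypersurface of degree $n+1$ in $\P^N$ has Milnor number at most $n^N$.
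\end{proposition}

Teissier proved that the Milnor numbers $1 = \mu^{(0)}, \mu^{(1)}, \mu^{(2)}, \dots$ of general linear sections form a log-convex sequence \cite{Tei73,Tei77}. We use this in the following form.

\begin{proposition}
\label{p:Teissier}
Let $p$ be an isolated singularity of a hypersurface $X \subset \A^{n+1}$, and let $Y$ be the section of $X$ by a general $N$-dimensional linear space through $p$. Then $\mu_p(Y)^{1/N} \le \mu_p(X)^{1/(n+1)}$.
\end{proposition}

The next bound is due to Pukhlikov.

\begin{proposition}
\label{p:Puk}
Let $X \subset \P^{n+1}$ be a hypersurface with $\dim \Sing X \le \delta \le n-4$. Let $Z \subset X$ be a complete intersection of $k$ members of $|\O_X(r)|$. Then the closed set $\{x \mid e_x(Z) > r^k\}$ has dimension at most $\delta+k$.
\end{proposition}

\begin{proof}
On a smooth hypersurface, this set has dimension less than $k$; see \cite[Proposition~5]{Puk02} and \cite[Remark~4.4]{dFEM03}. A general linear section of $X$ of codimension $\delta+1$ is smooth, and multiplicities do not decrease on restricting to it.
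\end{proof}

\subsection{Singularities of pairs}

Let $X$ be a normal variety with $K_X$ Cartier, $Z \subsetneq X$ a closed subscheme, and $c > 0$ a rational number. For a prime divisor $E$ on a resolution $X' \to X$, we denote its center by $c_X(E)$ and its log discrepancies by
\[
a_E(X) = \operatorname{ord}_E(K_{X'/X}) + 1, \qquad a_E(X,cZ) = a_E(X) - c\val_E(Z).
\]
The pair $(X,cZ)$ is \emph{log canonical} if $a_E(X,cZ) \ge 0$ for all $E$, and \emph{log terminal} if these inequalities are strict. It is \emph{canonical} if $a_E(X,cZ) \ge 1$ for all exceptional $E$, and \emph{terminal} if these inequalities are strict. A linear system in place of $Z$ stands for its base scheme.

The following two estimates are standard. The second is Corti's inequality \cite{Cor00,dFEM04} on a general surface through the point, combined with inversion of adjunction.

\begin{proposition}
\label{p:thresholds}
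Let $x$ be a smooth point of $X$.
\begin{enumerate}
\item If $D$ is an effective divisor and $c\,e_x(D) \le 1$, then $(X,cD)$ is canonical and log canonical near $x$.
\item If $Z$ is a complete intersection of codimension 2 and $c^2e_x(Z) \le 4$, then $(X,cZ)$ is log canonical near $x$.
\end{enumerate}
\end{proposition}

\begin{theorem}[Inversion of Adjunction \cite{Kaw07}]
\label{t:inv}
Let $H_1,\dots,H_k$ be effective Cartier divisors through a point $p \in X$, such that $H_1 \cap \dots \cap H_i$ is normal of codimension $i$ for every $i$. Let $Y = H_1 \cap \dots \cap H_k$, and assume that $Y \not\subset Z$. If $(Y,cZ|_Y)$ is log canonical near $p$, then so is $(X,cZ+H_1+\dots+H_k)$.
\end{theorem}

We denote the multiplier ideal of the pair by $\J(X,cZ)$. It is trivial exactly where the pair is log terminal, and its definition gives
\begin{equation}
\label{eq:J}
\val_E(\J(X,cZ)) > c\val_E(Z) - a_E(X).
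\end{equation}

\begin{theorem}[Nadel Vanishing {\cite[Section~9.4]{Laz04}}]
\label{t:Nadel}
Let $X$ be projective with hyperplane class $H$, and let $Z$ be cut out by forms of degree $r$. If $L$ is a Cartier divisor and $L - K_X - crH$ is ample, then $H^i(X,\O_X(L) \otimes \J(X,cZ)) = 0$ for $i > 0$.
\end{theorem}

\subsection{Bounds on colength}
\label{s:colength}

For the rest of this section, $Y = \{F=0\} \subset \A^N$ is a normal hypersurface through the origin $p$, with $N \ge 3$. We fix a divisor $E$ over $Y$ with center $p$ and set $v = \val_E$.

Choose local coordinates $t_1,\dots,t_{N-1}$ at a general point of $E$, with $E = \{t_1 = 0\}$. Expansion in powers of $t_1$ embeds $\CC(Y)$ in the field $K$ of Puiseux series in $t_1$ over the algebraic closure of $\CC(t_2,\dots,t_{N-1})$. The field $K$ is algebraically closed, and $v$ extends to it as the order in $t_1$. Differentiating term by term, we define for $g \in K$
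\[
\nabla g = \Big(t_1\frac{\partial g}{\partial t_1}, \frac{\partial g}{\partial t_2}, \dots, \frac{\partial g}{\partial t_{N-1}}\Big) \in K^{N-1}.
\]
For $\omega \in \bigwedge^i K^{N-1}$, let $v(\omega)$ be the least valuation of a coordinate of $\omega$. Then
\begin{equation}
\label{eq:nabla}
v(\omega \wedge \nabla g) \ge v(\omega) + v(g).
\end{equation}

Let $x_1,\dots,x_N$ be linear coordinates on $\A^N$, let $\partial_i = \partial/\partial x_i$, and let $\xi = (\xi_1,\dots,\xi_N) \in K^N$ be given by $\xi_i = x_i|_Y$. Thus $F(\xi) = 0$ and $v(\xi_i) > 0$. The $j$-th powers of constant vector fields span all homogeneous operators of order $j$ with constant coefficients. Taking $\partial_N$ in a general direction, we can therefore assume that
\begin{equation}
\label{eq:general}
v(\partial_N^jF(\xi)) = \min_{|\beta| = j} v(\partial^\beta F(\xi)) \quad\text{for all } j \ge 1.
\end{equation}
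In particular $\partial_NF(\xi) \ne 0$, so $\xi_1,\dots,\xi_{N-1}$ is a transcendence basis of $\CC(Y)$. For $i \le N-1$, define integers $w_i$ by
\[
w_1 + \dots + w_i = v(\nabla\xi_1 \wedge \dots \wedge \nabla\xi_i).
\]
They are positive by \eqref{eq:nabla}. After permuting $x_1,\dots,x_{N-1}$, we can also assume that
\begin{equation}
\label{eq:order}
v\Big(\bigwedge_{j \le N-1,\; j \ne i} \nabla\xi_j\Big) \ge w_1 + \dots + w_{N-2} \quad\text{for all } i \le N-1.
\end{equation}
Set
\[
\lambda = \frac{w_1 + \dots + w_{N-2}}{N-2}, \qquad w = w_{N-1}, \qquad J = v(\partial_NF(\xi)).
\]
The canonical sheaf of $Y$ is generated by $dx_1 \wedge \dots \wedge dx_{N-1}/\partial_NF$, and hence
\begin{equation}
\label{eq:a}
a_E(Y) = (N-2)\lambda + w - J.
\end{equation}
This is the usual comparison with the Mather log discrepancy, which here is $w_1 + \dots + w_{N-1}$ (cf.\ \cite[Section~2.4]{dF21}).

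The proof of the next lemma is a variant of the reduction to monomial ideals in \cite{dFEM04}.

\begin{lemma}
\label{l:colength}
Let $\eta = (\xi_1,\dots,\xi_{N-1},\eta_N) \in K^N$ with $v(\eta_N) > 0$. Let $\sigma$ and $r_2$ be positive real numbers, and let $r_1 \in (0,\infty]$. Let $\fb \subset R$ be an $\fm$-primary ideal generated by polynomials $G$ such that
\[
v(\partial_{N-1}^i\partial_N^jG(\eta)) \ge \sigma - ir_1 - jr_2 \quad\text{for all } i,j \ge 0,
\]
where only $i=0$ is considered if $r_1 = \infty$. Then
\[
\sigma^N \le e(\fb)\,\lambda^{N-2}\min\{w,r_1\}\,r_2.
\]
\end{lemma}

\begin{proof}
For a polynomial $G$, put
\[
u(G) = \min_{i,j}\big\{v(\partial_{N-1}^i\partial_N^jG(\eta)) + ir_1 + jr_2\big\}.
\]
This is a weighted order of the Taylor expansion of $G$ at $\eta$. So $u$ is a valuation centered at $\fm$, and $u(\fb) \ge \sigma$.

Order the monomials lexicographically, with $x_N > \dots > x_1$. If $i \le N-1$ and $g \in \CC[x_1,\dots,x_i]$, then the chain rule gives
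\[
\nabla\xi_1 \wedge \dots \wedge \nabla\xi_{i-1} \wedge \nabla(g(\xi)) = \partial_ig(\xi)\, \nabla\xi_1 \wedge \dots \wedge \nabla\xi_i.
\]
Therefore $v(g(\xi)) \le v(\partial_ig(\xi)) + w_i$ by \eqref{eq:nabla}. If $g$ has leading monomial $x^\alpha$, then $\partial_i^{\alpha_i}g$ lies in $\CC[x_1,\dots,x_{i-1}]$ and has leading monomial $x^\alpha/x_i^{\alpha_i}$. By induction on $i$, we get $v(g(\xi)) \le \alpha_1w_1 + \dots + \alpha_iw_i$.

Now let $G \in \CC[x_1,\dots,x_N]$ have leading monomial $x^\alpha$. Apply this estimate to $\partial_N^{\alpha_N}G$ if $w \le r_1$, and to $\partial_{N-1}^{\alpha_{N-1}}\partial_N^{\alpha_N}G$ otherwise. We obtain
\[
u(G) \le L(\alpha) := \sum_{i \le N-2}\alpha_iw_i + \alpha_{N-1}\min\{w,r_1\} + \alpha_Nr_2.
\]
Since $u(\fb^k) \ge k\sigma$, the monomials $x^\alpha$ with $L(\alpha) < k\sigma$ are linearly independent in $R/\fb^k$. Counting them as $k \to \infty$ yields
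\[
e(\fb) \ge \frac{\sigma^N}{w_1 \cdots w_{N-2}\min\{w,r_1\}\,r_2}.
\]
To conclude, note that $w_1 \cdots w_{N-2} \le \lambda^{N-2}$.
\end{proof}

\subsection{Log discrepancies and Milnor numbers}

Assume now that $Y$ is smooth in a punctured neighborhood of $p$, and define
\[
\gamma_p(Y) = \max_{1 \le t \le e_p(Y)} (t-1)\Big(\frac{\mu_p(Y)}{t^N}\Big)^{1/(N-2)},
\]
where $t$ is a real variable. The function $(t-1)t^{-N/(N-2)}$ increases for $1 \le t \le N/2$ and decreases afterwards. So the maximum is attained at $t = \min\{e_p(Y),N/2\}$.

\begin{theorem}
\label{t:local}
Assume that $\gamma_p(Y) < N-2$. Then for every $\fm$-primary ideal $\fb \subset R$ and every divisor $E$ over $Y$ with center $p$, we have
\[
a_E(Y) \ge \frac{N-2-\gamma_p(Y)}{e(\fb)^{1/(N-2)}}\,\val_E(\fb\cdot\O_Y).
\]
\end{theorem}

The main step is to apply Lemma~\ref{l:colength} to the partial derivatives of $F$. Their order at $\xi$ is only $J$, which is not always enough. In that case we move $\xi$ to a nearby point of the polar hypersurface $\{\partial_NF = 0\}$, where they vanish to higher order.

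\begin{lemma}
\label{l:polar}
With the notation of Section~\ref{s:colength}, we have $a_E(Y) \ge (N-2-\gamma_p(Y))\lambda$.
\end{lemma}

\begin{proof}
If $Y$ is smooth at $p$, then $J = 0$ and \eqref{eq:a} suffices. So assume that $m := e_p(Y) \ge 2$, which implies $J > 0$. Write $\mu = \mu_p(Y)$. Let $\rho$ be the smallest real number such that
\begin{equation}
\label{eq:rho}
v(\partial^\beta F(\xi)) \ge J + (1-|\beta|)\rho \quad\text{for all } \beta.
\end{equation}
For $|\beta| \le 1$, this inequality holds for every $\rho$, by \eqref{eq:general} and because $F(\xi) = 0$. Some derivative of order $m$ is a unit at $p$, so $\rho$ is well defined and
\[
0 < J \le (m-1)\rho.
\]
Set $\sigma = J + \max\{\rho-w,0\}$. We claim that
\begin{equation}
\label{eq:claim}
\sigma^N \le \mu\,\lambda^{N-2}\rho^2.
\end{equation}

If $w \ge \rho$, apply Lemma~\ref{l:colength} to the ideal $(\partial_1F,\dots,\partial_NF)$, with $\eta = \xi$ and $r_1 = r_2 = \rho$. Its hypothesis follows from \eqref{eq:rho}, and its conclusion is \eqref{eq:claim}.

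Suppose that $w < \rho$, and consider the polynomial
\[
P(T) = \partial_NF(\xi_1,\dots,\xi_{N-1},\xi_N+T) = \sum_j c_jT^j \in K[T].
\]
We have $v(c_0) = J$. By \eqref{eq:general} and the minimality of $\rho$, we also have $v(c_j) = J - j\rho$ for some $j \ge 1$. Factoring $P = c_0\prod(1-T/T_i)$, we see that some root, say $T_1$, satisfies $v(T_1) \ge \rho$. Let $\eta = (\xi_1,\dots,\xi_{N-1},\xi_N+T_1)$. Taylor's formula and \eqref{eq:rho} give
\begin{equation}
\label{eq:eta}
v(\partial^\beta F(\eta)) \ge J + (1-|\beta|)\rho \quad\text{for all } \beta.
\end{equation}
In particular, $v(F(\eta)) \ge J+\rho$. As $\partial_NF(\eta) = 0$, the chain rule reads
\[
\nabla(F(\eta)) = \sum_{i \le N-1}\partial_iF(\eta)\,\nabla\xi_i.
\]
Take the wedge product of both sides with the multivector appearing in \eqref{eq:order}. Using \eqref{eq:nabla}, we get
\[
v(\partial_iF(\eta)) \ge v(F(\eta)) - w \ge \sigma \quad\text{for } i \le N-1,
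\]
and the same bound is trivial for $i = N$. For $j \ge 1$ and any $i$, \eqref{eq:eta} gives
\[
v(\partial_N^j\partial_iF(\eta)) \ge J - j\rho \ge \sigma - j(2\rho-w).
\]
So Lemma~\ref{l:colength} applies to $(\partial_1F,\dots,\partial_NF)$ with $r_1 = \infty$ and $r_2 = 2\rho-w$. Since $w(2\rho-w) \le \rho^2$, this proves \eqref{eq:claim}.

Put $t = \sigma/\rho$, and note that $0 < t \le m$. By \eqref{eq:claim}, we have $\rho \le \lambda(\mu/t^N)^{1/(N-2)}$. By \eqref{eq:a} and the definition of $\sigma$,
\[
a_E(Y) \ge (N-2)\lambda + \rho - \sigma = (N-2)\lambda - (t-1)\rho.
\]
This is at least $(N-2)\lambda$ if $t \le 1$, and at least $(N-2-\gamma_p(Y))\lambda$ if $t \ge 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Let $\sigma = \val_E(\fb\cdot\O_Y)$. Every polynomial has nonnegative order at $\xi$. So Lemma~\ref{l:colength} applies to $\fb$ with $\eta = \xi$ and $r_1 = r_2 = \sigma$, and it gives $\sigma^{N-2} \le e(\fb)\lambda^{N-2}$. We conclude by Lemma~\ref{l:polar}.
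\end{proof}

\begin{remark}
Consider an isolated singularity of multiplicity $m \le N/2$ on a hypersurface of degree $d$ in $\A^N$. By Theorem~\ref{t:local} and Proposition~\ref{p:Bezout}, it is canonical if
\[
(m-1)\Big(\frac{d-1}m\Big)^{N/(N-2)} < N-2.
\]
For large $N$ this is close to optimal, since $x_1^d + \dots + x_{N-1}^d + x_N^m = 0$ is canonical if and only if $(m-1)\frac dm < N-1$.
\end{remark}

\section{Birational rigidity}

Let $X$ be a Fano variety of Picard number 1 with $\Q$-factorial terminal singularities. It is \emph{birationally superrigid} if the only birational maps from $X$ to Mori fiber spaces are isomorphisms. We use the following characterization, which goes back to \cite{IM71,Cor00}.

\begin{theorem}[Noether--Fano Criterion {\cite[Theorem~1.26]{CS08}}]
\label{t:NF}
Such a variety $X$ is birationally superrigid if and only if $(X,\frac1r\cH)$ is canonical for every $r > 0$ and every movable linear system $\cH \sim_\Q -rK_X$.
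\end{theorem}

From now on, $X \subset \P^{n+1}$ is a hypersurface of degree $n+1$ with $\dim\Sing X \le \delta$, where $\delta \ge 0$. We set
\[
N = n-1-\delta.
\]
For a closed point $p \in X$, let $Y_p \subset \P^N$ be the intersection of $X$ with $\delta+2$ general hyperplanes through $p$. It is smooth away from $p$, and $e_p(Y_p) = e_p(X)$. All our theorems will be deduced from the condition
\begin{equation}
\label{eq:star}
N \ge 3 \quad\text{and}\quad \gamma_p(Y_p) + (\delta+4)^{N/(N-2)} \le N-2 \ \text{ for every } p \in X.
\end{equation}

\begin{lemma}
\label{l:numerical}
Condition \eqref{eq:star} holds in the setting of Theorem~\ref{t:main}. It also holds, with $\delta = 0$, in the setting of Theorem~\ref{t:Milnor}.
\end{lemma}

\begin{proof}
Consider first Theorem~\ref{t:main}. Put $s = n/m$, $b = \delta+4$ and $q = N-2 = n-b+1$. For $s \ge 12$ we have $2\log s \le s/3+1$. Hence the assumption $s \ge 3b$ implies the more general one,
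\[
s - 2\log s \ge 2b-1.
\]
As $m \le n+1$, we have $s \ge 1/2$, and this inequality forces $s \ge 2b-1 \ge 7$. It follows that $N \ge (n+5)/2 > 2m$. Proposition~\ref{p:Bezout} now gives
\[
\gamma_p(Y_p) \le (m-1)s^{N/q} = (n-s)s^{2/q}.
\]
Since $b \le s$ and $n-s+b \le q-2\log s$, we obtain
\[
\gamma_p(Y_p) + b^{N/q} \le (n-s+b)s^{2/q} \le q\Big(1-\frac{2\log s}q\Big)\exp\Big(\frac{2\log s}q\Big) \le q.
\]

In the setting of Theorem~\ref{t:Milnor}, we have $N = n-1 \ge 10$. If $e_p(X) \le n/12$, then the computation above applies at $p$, with $m = e_p(X)$. At every other point, smooth or not, Proposition~\ref{p:Teissier} gives $\mu_p(Y_p) \le \theta^N$ with $\theta = N-7$. We bound $\gamma_p(Y_p)$ by the value at $t = N/2$ and use the inequality $x^{2/q} \le 1 + \frac2q(x-1)$:
\[
\gamma_p(Y_p) \le \frac{q\theta}N\Big(\frac{2\theta}N\Big)^{2/q} \le \theta - \frac{28\,\theta}{N^2}.
\]
It remains to check that $4^{N/(N-2)} \le 5 + 28(N-7)/N^2$. For $N \ge 15$, the left side is less than 5. For $10 \le N \le 14$, the left side is less than $5.7$ and the right side is at least $5.84$.
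\end{proof}

The next proposition will be used both for superrigidity and for K-stability.

\begin{proposition}
\label{p:global}
Assume \eqref{eq:star}. Let $Z \subsetneq X$ be a closed subscheme, possibly empty, cut out by forms of degree $r$, and let $0 < c \le 2/r$. Suppose that $(X,cZ)$ is log canonical outside a closed set of dimension at most $\delta+2$. Then every divisor $E$ over $X$ satisfies
\[
a_E(X,\tfrac c2Z) \ge \delta + 2 - \dim c_X(E).
\]
\end{proposition}

\begin{proof}
Fix a closed point $p \in X$ and let $Y = Y_p$. This is a normal hypersurface with $\O_Y(K_Y) = \O_Y(\delta+1)$. By Bertini's theorem, $(Y,cZ|_Y)$ is log canonical outside a finite set.

We claim that $(Y,\frac c2Z|_Y)$ is log canonical near $p$. Otherwise, there are a divisor $E'$ over $Y$ with center $p$ and a positive rational number $c' < c$ such that
\[
c'\val_{E'}(Z|_Y) > 2a_{E'}(Y).
\]
As $Y$ is smooth away from $p$ and $c' < c$, the multiplier ideal $\J = \J(Y,c'Z|_Y)$ defines a finite scheme $\Sigma$. By \eqref{eq:J},
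\begin{equation}
\label{eq:contradiction}
\val_{E'}(\J) > a_{E'}(Y).
\end{equation}
The right side is positive by Theorem~\ref{t:local}, so $p \in \Sigma$.

Since $c'r < 2$, Theorem~\ref{t:Nadel} gives $H^1(Y,\J(\delta+3)) = 0$. Hence $\Sigma$ imposes independent conditions on forms of degree $\delta+3$ on $\P^N$. Its ideal sheaf in $\P^N$ is therefore $(\delta+4)$-regular in the sense of Castelnuovo and Mumford, and so it is generated by forms of degree $\delta+4$. Let $\fb$ be the stalk of this sheaf at $p$. Proposition~\ref{p:Bezout} gives $e(\fb) \le (\delta+4)^N$. Then Theorem~\ref{t:local} and \eqref{eq:star} imply that $a_{E'}(Y) \ge \val_{E'}(\J)$. This contradicts \eqref{eq:contradiction} and proves the claim.

Let $H_1,\dots,H_{\delta+2}$ be the hyperplane sections that cut out $Y$. Their successive intersections are hypersurfaces that are smooth in codimension one, hence normal. By Theorem~\ref{t:inv}, the pair $(X,\frac c2Z + \sum H_i)$ is log canonical near $p$. Each $H_i$ passes through $p$, so the proposition holds for all divisors with center $p$.

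Finally, let $E$ have center $T$ of dimension $j > 0$, and realize it on a log resolution of $(X,Z)$. Take a component of the fiber of $E \to T$ over a general point $p \in T$. It is smooth of codimension $j+1$, and it lies on no other divisor in the exceptional locus or in the inverse image of $Z$. Blowing it up produces a divisor with center $p$ and log discrepancy $a_E(X,\frac c2Z) + j$. By the case already treated, this number is at least $\delta+2$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:Milnor}]
By Lemma~\ref{l:numerical}, condition \eqref{eq:star} holds. The affine cone over $X$ is a hypersurface whose singular locus has codimension at least $n-\delta \ge 4$. It is therefore factorial, by Grothendieck's theorem \cite[Expos\'e~XI, Corollaire~3.14]{Gro68}. So $X$ is factorial, and its class group is generated by the hyperplane class, which is $-K_X$.

Proposition~\ref{p:global} with $Z = \emptyset$ gives $a_E(X) \ge 2$ for every divisor $E$ with center in $\Sing X$. Hence $X$ is terminal.

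Let $\cH \subset |-rK_X|$ be a movable linear system, and let $Z = D \cap D'$ for two general members $D,D' \in \cH$. By Proposition~\ref{p:Puk}, we have $e_x(Z) \le r^2$ outside a closed set of dimension at most $\delta+2$. By Proposition~\ref{p:thresholds}, the pair $(X,\frac2rZ)$ is log canonical outside the union of this set with $\Sing X$.

Let $E$ be an exceptional divisor over $X$, with center $T$. The base scheme of $\cH$ is contained in $Z$, so
\[
a_E(X,\tfrac1r\cH) \ge a_E(X,\tfrac1rZ) \ge a_E(X,\tfrac1rD).
\]
If $\dim T \le \delta+1$, then the middle term is at least 1 by Proposition~\ref{p:global}. If $\dim T \ge \delta+2$, then a general point $x \in T$ is a smooth point of $X$, and $e_x(D) \le r$ by Proposition~\ref{p:Puk}. In this case the last term is at least 1 by Proposition~\ref{p:thresholds}. Thus $(X,\frac1r\cH)$ is canonical, and Theorem~\ref{t:NF} completes the proof.
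\end{proof}

The following examples show that the bound in Theorem~\ref{t:main} has the right order of magnitude in both $m$ and $\delta$.

\begin{example}
\label{e:fibration}
Let $m \ge 2$, $\delta \ge 1$ and $n+1 = m(\delta+2)$. In coordinates $x_0,\dots,x_\delta,y_0,\dots,y_{n-\delta}$, let $X$ be defined by
\[
G^m = \sum_{i=0}^{n-\delta}y_i^{n+1}, \quad\text{where}\quad G = \sum_{i=0}^\delta x_i^{\delta+1}y_i.
\]
At a singular point, Euler's relation in the variables $x_i$ gives $G = 0$, and then the derivatives in the variables $y_i$ give $y = 0$. So $\Sing X = \{y=0\} \cong \P^\delta$. Since $G$ has multiplicity one at every point of this space, $X$ has multiplicity $m$ there.

A general fiber of the projection from $\Sing X$ is a union of $m$ affine Fermat hypersurfaces of degree $\delta+1$ in $\A^{\delta+1}$. Their closures in $\P^{\delta+1}$ are Fano manifolds. Hence $X$ is birational to a Mori fiber space over a base of positive dimension, and it is not birationally superrigid.
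\end{example}

\begin{example}
\label{e:isolated}
Let $m \ge 2$ and $n+1 = 3m$. In coordinates $x,y_0,\dots,y_n$, let $X$ be defined by
\[
Q^mG + \sum_{i=0}^ny_i^{3m} = 0,
\]
where $Q = xy_0 + y_1^2$ and $G$ is a general form of degree $m$. By Bertini's theorem, $X$ is smooth where $Q \ne 0$. It follows that its only singular point is $p = (1:0:\dots:0)$, which has multiplicity $m$. As above, $X$ is factorial of Picard number 1.

In the chart $x = 1$, the functions $Q,y_1,\dots,y_n$ are local coordinates at $p$. Give them the weights $3,1,\dots,1$, so that $y_0$ has weight 2. The initial form of the equation is $G(p)Q^m + \sum_{i \ge 1}y_i^{3m}$, and it defines a smooth hypersurface in the smooth locus of $\P(3,1,\dots,1)$. The weighted blow-up is therefore a resolution of $X$. Its exceptional divisor has $a_E(X) = n+3-3m = 2$, so $X$ is terminal.

The pencil $\cH \subset |-2K_X|$ spanned by $Q$ and $y_0^2$ is movable, and $\val_E(\cH) = 3$. Thus $a_E(X,\frac12\cH) = \frac12$, and $X$ is not birationally superrigid by Theorem~\ref{t:NF}. For $m = 2$, this is the sextic fivefold mentioned in the introduction.
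\end{example}

\begin{remark}
For isolated double points of arbitrary type, superrigidity holds for $n \ge 24$ and can fail for $n = 5$. We do not know the exact range. We also do not know whether the bound on the Milnor number in Theorem~\ref{t:Milnor} can be relaxed to $\mu_p(X) < (n-2)^{n+1}$, which would be optimal.
\end{remark}

\section{K-stability}

We refer to \cite[Section~4]{dF21} for the valuative definition of K-stability. All we need is the following criterion.

\begin{theorem}[{\cite[Theorem~1.2 and Corollary~3.1]{SZ19}}]
\label{t:SZ}
A birationally superrigid Fano variety $X$ is K-stable if every effective $\Q$-divisor $D \sim_\Q -K_X$ satisfies $\lct(X,D) > \frac12$.
\end{theorem}

The condition on divisors follows from Proposition~\ref{p:global}.

\begin{proposition}
\label{p:alpha}
If $X$ satisfies \eqref{eq:star}, then $\lct(X,D) > \frac12$ for every effective $\Q$-divisor $D \sim_\Q -K_X$.
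\end{proposition}

\begin{proof}
Choose $r$ such that $Z = rD$ belongs to $|\O_X(r)|$. By Propositions~\ref{p:Puk} and~\ref{p:thresholds}, there is a closed set $B \supset \Sing X$ of dimension at most $\delta+1$ outside which $(X,D)$ is log canonical. So $(X,\frac12D)$ is log terminal outside $B$. If $E$ is a divisor with center in $B$, then Proposition~\ref{p:global} with $c = 1/r$ gives $a_E(X,\frac12D) \ge 1$. Hence $(X,\frac12D)$ is log terminal everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:K}]
We have shown that $X$ is birationally superrigid and satisfies \eqref{eq:star}. So it is K-stable by Proposition~\ref{p:alpha} and Theorem~\ref{t:SZ}. By \cite{LXZ22}, every K-stable Fano variety with log terminal singularities has a weak K\"ahler--Einstein metric.
\end{proof}

\end{document}
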